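\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CP}{{\mathcal P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\wind}{wind}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Spectral gaps of almost Mathieu operators]
{A short proof of the asymptotics of spectral gaps of almost Mathieu operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
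We give a short proof of the theorem of Leguil--You--Zhao--Zhou on the
exponential asymptotics of the spectral gaps of non-critical almost Mathieu
operators. It yields the exact rate found by Ge--You--Zhou and applies to every
Brjuno frequency. It uses no KAM scheme, localization or almost reducibility,
and it does not assume that the gaps are open. Both bounds follow from one
estimate on Floquet solutions outside the spectrum, by comparing winding
numbers.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\lambda>0$, $\alpha\in\R\setminus\Q$ and $\theta\in\T:=\R/\Z$. The
\textit{almost Mathieu operator} acts on $\ell^2(\Z)$ by
$$
(H_{\lambda,\alpha,\theta}\psi)_n
=\psi_{n+1}+\psi_{n-1}+2\lambda\cos2\pi(\theta+n\alpha)\,\psi_n .
$$
Its spectrum $\Sigma_{\lambda,\alpha}$ is the same for all $\theta$. The
\textit{integrated density of states}
$$
N_{\lambda,\alpha}(E):=\int_\T
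\la\delta_0,\mathbf 1_{(-\infty,E]}(H_{\lambda,\alpha,\theta})\delta_0\ra\,d\theta
$$
is continuous, and the measure $dN_{\lambda,\alpha}$ has support
$\Sigma_{\lambda,\alpha}$. On each \textit{spectral gap}, that is, each bounded
component of $\R\setminus\Sigma_{\lambda,\alpha}$, one has
$N_{\lambda,\alpha}\equiv k\alpha$ mod $\Z$ for exactly one integer $k\ne0$
\cite{JM}. We write $G_k(\lambda)$ for the gap with label $k$ and
$|G_k(\lambda)|$ for its length, which is taken to be $0$ if there is no such
gap.

\subsection{Estimates on spectral gaps}
The Dry Ten Martini Problem asks whether $|G_k(\lambda)|>0$ for all $k\neq0$.
We are concerned with the finer question of how this length depends on $k$.
Let $q_n$ be the denominators of the continued fraction approximants of
$\alpha$. One calls $\alpha$ a \textit{Brjuno number} if
\begin{equation}\label{brjuno}
\sum_{n\geq0}\frac{\ln q_{n+1}}{q_n}<\infty .
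\end{equation}
Every Diophantine $\alpha$ is a Brjuno number, because then
$\ln q_{n+1}=O(\ln q_n)$.

\begin{theorem}\label{main}
Let $\alpha$ be a Brjuno number and let $\lambda>0$, $\lambda\neq1$. For every
$\delta\in(0,1)$ there is $C=C(\lambda,\alpha,\delta)>0$ such that
$$
C^{-1}e^{-(1+\delta)|\ln\lambda|\,|k|}\ \leq\ |G_k(\lambda)|\ \leq\
Ce^{-(1-\delta)|\ln\lambda|\,|k|},\qquad\forall\ k\in\Z\setminus\{0\}.
$$
\end{theorem}

We now compare this with earlier work. For Diophantine $\alpha$ and
$0<\lambda<1$, Leguil--You--Zhao--Zhou \cite[Theorem 1.1]{LYZZ} proved
$$
\tilde C(\lambda,\alpha)\,\lambda^{\tilde\xi|k|}\leq|G_k(\lambda)|\leq
C(\lambda,\alpha,\xi)\,\lambda^{\xi|k|}
$$
for every $\xi\in(0,1)$ and some numerical constant $\tilde\xi>1$, together
with the dual statement for $\lambda>1$. Theorem \ref{main} contains their
theorem, with any $\tilde\xi>1$. Their proof combines sharp almost
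localization, the corona theorem, a KAM scheme, the Moser--P\"oschel argument,
and a key estimate from the solution of the non-critical Dry Ten Martini
Problem by Avila--You--Zhou \cite{AYZ}. The other results of \cite{LYZZ}, on
general potentials, homogeneity and the Toda flow, are not treated here.

The exact rate $\lim|k|^{-1}\ln|G_k(\lambda)|=-|\ln\lambda|$ is due, for
Diophantine $\alpha$, to Ge--You--Zhou \cite[Theorem 1.1]{GYZ}, who refined the
almost reducibility and duality arguments. Qualitative gap opening has recently
been extended to subcritical Type~I operators; see Ge \cite{Ge}, and the proof
by Li, based on the hyperbolic projection of the dual operator, that is cited
there.

Our contribution is the proof. Besides classical function theory, it uses only
the general facts recalled in Section \ref{prelim}: hyperbolicity outside the
spectrum, the Thouless formula, Aubry duality, and the uniform subadditive
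ergodic theorem.

\subsection{Ideas of the proof}
Let $\lambda<1$. The proof in \cite{LYZZ} reduces the cocycle at the edge of a
gap. We work instead at real or complex energies $E$ outside the spectrum.
There the cocycle is hyperbolic, and two Floquet solutions $u_\pm$ are obtained
by solving scalar cohomological equations. By duality they are holomorphic for
$2\pi|\Im z|<|\ln\lambda|$. The main estimate, Proposition \ref{floquet}, says
that on any smaller strip the angle between them is at least a constant times
the Lyapunov exponent $L(E)$.

If $E\in G_k(\lambda)$, a product of linear forms in $u_+$ and $u_-$ winds $k$
times around $0$. It must therefore grow across the strip, and the upper bound
follows from Jensen's formula.

For the lower bound we take non-real energies whose rotation number corresponds
exactly to the label $k$. The two Floquet solutions then give orthogonal
approximate eigenvectors of one dual operator. If $L(E)$ is small, a Wronskian
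identity shows that some combination of them has almost no low Fourier modes.
This forces a large winding number, which turns out to be $|k|/2$.

Several ideas are borrowed. Estimating the angle between the invariant
directions in a strip through the Lyapunov exponent, by potential theory and
density of orbits, comes from Avila's work on the Almost Reducibility
Conjecture \cite{Av}. The iteration in Lemma \ref{domar} is Domar's \cite{Do};
see also \cite{Lo}. The use of the dual Wronskian is Puig's \cite{Pu}, and was
made quantitative in \cite{AYZ}. Propagating the smallness of a trigonometric
polynomial along an orbit is a device of Avila--Jitomirskaya \cite{AJ}. No
result of these papers is assumed.

\section{Preliminaries}\label{prelim}

Until the last paragraph of the paper we fix $0<\lambda<1$ and a Brjuno number
$\alpha$. Constants $c,C>0$ may depend on both. We write
$$
v(z):=2\lambda\cos2\pi z,\qquad \gamma:=-\ln\lambda,\qquad
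h:=\gamma/2\pi,\qquad d(E):=\dist(E,\Sigma),
$$
where $\Sigma:=\Sigma_{\lambda,\alpha}\subset[-4,4]$, and we put
$N:=N_{\lambda,\alpha}$. Euclidean norms of vectors and operator norms of
matrices are denoted by $|\cdot|$. The norms $\|\cdot\|_2$ and
$\|\cdot\|_\infty$ are taken over $[0,1]$.

Let $\T_r:=\{z\in\C/\Z:|\Im z|<r\}$ and
$[\varphi]_y:=\int_\T\varphi(x+iy)\,dx$. If $f\colon\R\to\C\setminus\{0\}$ is
continuous and $f(\cdot+1)=\pm f$, then $\wind f\in\frac12\Z$ is the increment
of $\frac1{2\pi}\arg f$ over $[0,1]$. For $f$ holomorphic on $\T_r$ and
zero-free on $\T$, Jensen's formula gives
\begin{equation}\label{jensen}
[\ln|f|]_y\geq[\ln|f|]_0-2\pi y\wind f,\qquad|y|<r .
\end{equation}

\subsection{Continued fraction expansion}
The approximants satisfy $|\alpha-p_n/q_n|<q_n^{-2}$. Consequently,
\begin{equation}\label{dense}
\{j\alpha:0\leq j<q_n\}+\Z\quad\text{meets every closed interval of length }2/q_n .
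\end{equation}
By \eqref{brjuno} we have $\ln q_{n+1}=o(q_n)$, and so
$|e^{2\pi ij\alpha}-1|\geq e^{-o(|j|)}$. Dividing Fourier coefficients, we see
that every holomorphic function on $\T_h$ with mean zero has the form
$\phi(\cdot+\alpha)-\phi$ with $\phi$ holomorphic on $\T_h$. No bound on $\phi$
will be needed.

\subsection{Schr\"odinger cocycles}
For $E\in\C$ let
$$
S_E(z):=\begin{pmatrix}E-v(z)&-1\\1&0\end{pmatrix},\qquad
\CA_n(z):=S_E(z+(n-1)\alpha)\cdots S_E(z).
$$
Thus $\CA_n(x)$ maps $(\psi_0,\psi_{-1})$ to $(\psi_n,\psi_{n-1})$ when
$H_{\lambda,\alpha,x}\psi=E\psi$. The Lyapunov exponent is
$L(E):=\lim\frac1n[\ln|\CA_n|]_0$. The following standard facts hold for every
continuous real potential.
\begin{itemize}
\item[(F1)] If $E\notin\Sigma$, then $L(E)>0$ and there is a splitting
$\C^2=\CE^+(x)\oplus\CE^-(x)$ into lines with
$S_E(x)\CE^\pm(x)=\CE^\pm(x+\alpha)$. It is continuous in $(x,E)$ and
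holomorphic in $E$ (Weyl solutions; see \cite{Jo}). By unique ergodicity,
$\frac1n\ln|\CA_n(x)a|\to\pm L(E)$ uniformly in $x\in\T$ and in unit vectors
$a\in\CE^\pm(x)$. The line $\CE^\pm(x)$ consists of the initial data of the
solutions that are bounded at $\mp\infty$, and these decay exponentially there.
\item[(F2)] $L(E)=\int\ln|E-E'|\,dN(E')$ for all $E\in\C$ (Thouless formula,
\cite{AS}).
\item[(F3)] $\frac1n\ln\sup_{x\in\T}|\CA_n(x)|\to L(E)$ for all $E\in\C$
\cite{Fu}.
\end{itemize}

On $\Omega:=\{\Im E\geq0\}\setminus\Sigma$ we use the Floquet exponent of
Johnson--Moser \cite{JM},
$$
w(E):=\int\log(E-E')\,dN(E'),\qquad\arg(E-E')\in[0,\pi].
$$
Its real part is $L$. Its imaginary part equals $\pi(1-N)$ on
$\R\setminus\Sigma$, and is the Poisson integral of $\pi(1-N)$ in the upper
half-plane. For $a=(a_1,a_2)\in\C^2$ put
$$
\ell_\pm(a):=a_1\pm ia_2,\qquad Q(a):=\Im(a_1\bar a_2),\qquad\text{so that}\quad
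|\ell_\pm(a)|^2=|a|^2\pm2Q(a).
$$

\begin{lemma}\label{weyl}
Let $E\in\Omega$.
\begin{enumerate}
\item If $0\neq a\in\CE^\pm(x)$, then $|\ell_\pm(a)|\geq|a|$. If also
$\Im E>0$, then $\pm Q(a)>0$.
\item Define $e_\pm(x)\in\CE^\pm(x)$ by $\ell_\pm(e_\pm)=1$, and write
$S_Ee_\pm=\mu_\pm e_\pm(\cdot+\alpha)$. Then $\mu_\pm$ has a continuous
logarithm on $\T$ whose mean is $\pm w(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every solution satisfies
$Q(\psi_{n+1},\psi_n)-Q(\psi_n,\psi_{n-1})=\Im E\,|\psi_n|^2$. Summing over the
half-line on which it decays gives (1).

The function $\mu_\pm$ is continuous and zero-free on $\T\times\Omega$, and
holomorphic in $E$. As $E\to\infty$, the lines $\CE^+$ and $\CE^-$ tend to the
first and second coordinate axes, so $\mu_\pm=E^{\pm1}(1+o(1))$ uniformly in
$x$. Since $\Omega$ is simply connected, $\mu_\pm$ has a continuous logarithm
on $\T\times\Omega$ that equals $\pm\log E+o(1)$ at infinity. Its mean over
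$\T$ is holomorphic for $\Im E>0$ and has real part $\pm L$. Hence it differs
from $\pm w$ by a constant, which is $0$ by the behavior at infinity.
\end{proof}

\subsection{Aubry duality}
For $\zeta\in\C$ consider the operator
$$
D_\zeta f:=e^\zeta f(\cdot+\alpha)+e^{-\zeta}f(\cdot-\alpha)+vf
\qquad\text{on }L^2(\T).
$$
For real $\theta$, the matrix of $D_{2\pi i\theta}$ in the Fourier basis is the
\textit{dual operator} $\lambda H_{1/\lambda,\alpha,\theta}$. We use duality in
the following form.
\begin{itemize}
\item[(F4)] $N_{\lambda,\alpha}(E)=N_{1/\lambda,\alpha}(E/\lambda)$ for all
$E\in\R$ \cite{AS}.
\end{itemize}
Hence the dual operator has spectrum $\Sigma$. By (F2), its Lyapunov exponent
at the energy $E$ is $L(E)+\gamma$.

\section{Quantitative Floquet solutions}

\subsection{Almost invariant subharmonic functions}
The next lemma turns a bound at one point of each horizontal line into a bound
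everywhere.

\begin{lemma}\label{domar}
Let $0<r<R$ and $K>0$. There is $C=C(\alpha,R-r,K)$ with the following
property. If $\varphi$ is continuous and subharmonic on $\T_R$, and
$$
\varphi(z+\alpha)\leq\varphi(z)+K\quad(z\in\T_R),\qquad
\min_{x\in\T}\varphi(x+iy)\leq0\quad(|y|<R),
$$
then $\varphi(z)\leq C$ for $|\Im z|\leq r$.
\end{lemma}

\begin{proof}
There is an absolute constant $C_0>1$ such that every superharmonic $P\geq0$ on
the unit disc satisfies
\begin{equation}\label{harnack}
2\int_{-1/4}^{1/4}\ \sup_{|x|\leq1/4}P(x+iy)\,dy\leq C_0P(0).
\end{equation}
Indeed, by the Riesz--Herglotz representation it suffices to check this for
Poisson kernels and for Green functions
$P(z)=\ln|(1-\bar\zeta z)/(z-\zeta)|$. If $P$ is harmonic for $|z|<\frac12$, it
follows from Harnack's inequality. In the remaining case $|\zeta|<\frac12$, we
have $P(0)\geq\ln2$ and $P(x+iy)\leq\ln(2/|y-\Im\zeta|)$, whose integral is
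bounded.

For $s\geq2K$, let $q=q(s)$ be the largest $q_n$ with $Kq_n\leq s/2$. Suppose
that $\varphi(z_0)\geq s$ and that the closed disc $|z-z_0|\leq4/q$ lies in the
strip. Let $M$ be the maximum of $\varphi$ on this disc. By \eqref{dense} and
the hypotheses, every closed horizontal segment of length $2/q$ contains a
point where $\varphi\leq s/2$. Applying \eqref{harnack} to $M-\varphi$ on the
rescaled disc gives
$$
M-s/2\leq C_0(M-s).
$$
So the disc contains a point $z_1$ with $\varphi(z_1)\geq bs$, where
$b:=(C_0-\frac12)/(C_0-1)>1$.

By \eqref{brjuno} we can fix $s$, depending only on $\alpha$, $R-r$ and $K$, so
large that
$$
\sum_{j\geq0}\frac4{q(b^js)}\leq
\sum_{n:\,q_n\geq q(s)}\frac{4(1+\log_bq_{n+1})}{q_n}<R-r .
$$
If $\varphi(z_0)\geq s$ and $|\Im z_0|\leq r$, iteration produces points $z_j$
in a compact subset of $\T_R$ with $\varphi(z_j)\geq b^js$. This is impossible,
so $C=s$ works.
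\end{proof}

\subsection{Floquet solutions in the strip}

\begin{prop}\label{floquet}
Let $E\in\Omega$, $|E|\leq5$, and write $w=w(E)$, $L=L(E)$. There are
holomorphic maps $u_\pm\colon\T_h\to\C^2$, with $u_\pm(x)\in\CE^\pm(x)$ on
$\T$, such that
$$
S_Eu_\pm=e^{\pm w}u_\pm(\cdot+\alpha),\qquad\det(u_+,u_-)=1,\qquad
\wind\ell_\pm(u_\pm)=0,\qquad\|u_\pm\|_2\geq1 .
$$
For every $r\in(0,h)$ there is $C_r$, independent of $E$, such that
\begin{equation}\label{apriori}
|u_+(z)|\,|u_-(z)|\leq C_r/L\quad\text{and}\quad|u_\pm(z)|\leq C_r/L
\qquad\text{for }|\Im z|\leq r .
\end{equation}
\end{prop}

\begin{proof}
\textit{Extension of the invariant lines.} For $\theta\in\T$ let
$g_\theta:=(D_{2\pi i\theta}-E)^{-1}1$. Its Fourier coefficients are square
summable and solve the dual eigenvalue equation away from the index $0$. The
dual Lyapunov exponent exceeds $\gamma$, so (F1) gives
$|\hat g_\theta(j)|\leq C(E)e^{-\gamma|j|}$ uniformly in $\theta$. Therefore
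$$
\psi_n(z):=\int_\T e^{2\pi in\theta}g_\theta(z+n\alpha)\,d\theta
$$
is holomorphic on $\T_h$. For real $x$ the sequence $\psi(x)$ is bounded, and
substitution gives $(H_{\lambda,\alpha,x}-E)\psi(x)=\delta_0$. Hence
$$
\xi_+(x):=(\psi_0,\psi_{-1})(x)\in\CE^+(x),\qquad
\xi_-(x):=(\psi_1,\psi_0)(x-\alpha)\in\CE^-(x).
$$
Neither map vanishes identically. Otherwise the equation at $n=0$ would make
the other one a constant coordinate vector, and no coordinate axis is invariant
under $S_E$.

By the Weierstrass theorem on the annulus $\T_h$, we may divide $\xi_\pm$ by a
holomorphic function so as to remove its zeros. After multiplying by a power of
$e^{2\pi iz}$, we may also assume that $\wind\ell_\pm(\xi_\pm)=0$.

\smallskip
\textit{Construction of $u_\pm$.} By analytic continuation,
$S_E\xi_\pm=\nu_\pm\xi_\pm(\cdot+\alpha)$ on $\T_h$, with $\nu_\pm$ holomorphic
and zero-free. On $\T$ we have
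$\nu_\pm=\mu_\pm\,\ell_\pm(\xi_\pm)/\ell_\pm(\xi_\pm(\cdot+\alpha))$. By Lemma
\ref{weyl}(2), $\nu_\pm$ therefore has a holomorphic logarithm on $\T_h$ with
mean $\pm w$. Write it as $\pm w+\phi_\pm(\cdot+\alpha)-\phi_\pm$ and put
$u_\pm:=e^{\phi_\pm}\xi_\pm$. Then $S_Eu_\pm=e^{\pm w}u_\pm(\cdot+\alpha)$ and
$\wind\ell_\pm(u_\pm)=0$.

The function $\det(u_+,u_-)$ is invariant under translation by $\alpha$, so it
is a nonzero constant. Rescale $u_\pm$ so that this constant is $1$ and
$[\ln|u_+|]_0=[\ln|u_-|]_0$. Since $|u_+||u_-|\geq1$, both means are
nonnegative. In particular $\|u_\pm\|_2\geq1$.

\smallskip
\textit{The estimates.} On $\T_h$ we have $|v|\leq2$, so $|S_E^{\pm1}|\leq8$
and $e^L\leq8$. Thus translation by $\alpha$ increases each of the subharmonic
functions $\ln|u_+|$, $\ln|u_-|$ and $\ln(|u_+||u_-|)$ by at most $K:=\ln64$.

If $a,b\in\C^2$ are unit vectors, then $|a-b|\leq\sqrt2\,|\det(a,b)|$ after $b$
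is multiplied by a suitable unimodular number. Hence
$\ln(|S_Ea|/|S_Eb|)\leq64\sqrt2\,|\det(a,b)|$. Apply this to $u_\pm/|u_\pm|$
and average over the line $\Im z=y$. We obtain
$$
2L=\Big[\ln\frac{|S_Eu_+|}{|u_+|}-\ln\frac{|S_Eu_-|}{|u_-|}\Big]_y
\leq64\sqrt2\,\Big[\frac1{|u_+||u_-|}\Big]_y .
$$
So every horizontal line contains a point where $|u_+||u_-|\leq64/L$. Lemma
\ref{domar}, applied to $\ln(L|u_+||u_-|/64)$, gives the first bound in
\eqref{apriori}.

Next, \eqref{jensen} and Lemma \ref{weyl}(1) give
$$
\ln\sqrt2+[\ln|u_\pm|]_y\geq[\ln|\ell_\pm(u_\pm)|]_y\geq
[\ln|\ell_\pm(u_\pm)|]_0\geq[\ln|u_\pm|]_0\geq0 .
$$
Take $R:=(r+h)/2$. Combining this with the first bound, we get
$[\ln|u_\pm|]_y\leq\ln(2C_R/L)$ for $|y|<R$. Lemma \ref{domar}, applied on
$\T_R$ to $\ln|u_\pm|-\ln(2C_R/L)$, gives the second bound.
\end{proof}

Let $f_\pm$ be the first component of $u_\pm$. The equation for $u_\pm$ means
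that
\begin{equation}\label{scalar}
u_\pm=(f_\pm,\ e^{\mp w}f_\pm(\cdot-\alpha)),\qquad D_{\pm w}f_\pm=Ef_\pm .
\end{equation}

\begin{corollary}\label{growth}
For $E\in\Omega$ with $|E|\leq5$,
\begin{equation}\label{distance}
d(E)\leq CL(E),\qquad
d(E)\geq\frac{cL(E)}{\|f_+\|_\infty\|f_-\|_\infty},\qquad d(E)\geq cL(E)^3 .
\end{equation}
Moreover, uniformly in $E\in\Sigma$, in real phases and in $n\geq1$, we have
$|\CA_n|\leq Cn^6$, and for every $\varepsilon>0$ the $n$-step transfer
matrices of the dual operator have norm at most
$C_\varepsilon e^{(\gamma+\varepsilon)n}$.
\end{corollary}

\begin{proof}
By \eqref{scalar}, $E$ is an eigenvalue of $D_w$. This operator is within
$2\sinh L$ of the self-adjoint operator $D_{i\Im w}$, whose spectrum is
$\Sigma$. This proves the first inequality. The solutions
$e^{\pm nw}f_\pm(x+n\alpha)$ have Wronskian $1$, so the $(m,n)$ entry of
$(H_{\lambda,\alpha,x}-E)^{-1}$ is bounded by
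$\|f_+\|_\infty\|f_-\|_\infty e^{-L|m-n|}$. The Schur test gives the second
inequality, and \eqref{apriori} then gives the third.

Let $d(E)=n^{-3}$ and $\Im E\geq0$. By \eqref{distance},
$cn^{-3}\leq L\leq C/n$. The matrix $(u_+,u_-)$ diagonalizes the cocycle, so
$|\CA_n(x)|\leq CL^{-2}e^{nL}\leq Cn^6$. Complex conjugation gives the same
bound when $\Im E<0$. Since $\CA_n(x)$ is a polynomial in $E$, the maximum
principle extends it to $\{d(E)\leq n^{-3}\}\supset\Sigma$.

In particular $L=0$ on $\Sigma$ (a result of \cite{BJ}), so the dual Lyapunov
exponent equals $\gamma$ there. By (F3), for each $E\in\Sigma$ there is $n$
such that the supremum over the phase of the norm of the dual $n$-step matrix
is less than $e^{(\gamma+\varepsilon)n}$. This persists for nearby energies.
Compactness of $\Sigma$ and submultiplicativity give the last assertion.
\end{proof}

\section{Gap estimates via winding numbers}

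\subsection{Upper bound}

\begin{prop}\label{upper}
For every $r\in(0,h)$ there is $C_r'$ such that
$|G_k(\lambda)|\leq C_r'e^{-2\pi r|k|}$ for all $k\neq0$.
\end{prop}

\begin{proof}
We may assume that the gap is open. Let $E$ be its midpoint. The line
$\CE^+(x)$ is invariant under complex conjugation, so $\bar u_+=gu_+$ on $\T$,
with $g$ continuous and $|g|=1$. Conjugating the equation for $u_+$ gives
$$
g(x+\alpha)=e^{2i\Im w}g(x)=e^{-2\pi ik\alpha}g(x).
$$
Hence $g$ is a constant multiple of $e^{-2\pi ikx}$. It follows that
$\ell_-(u_+)=\overline{g\,\ell_+(u_+)}$ has winding number $k$ and modulus at
least $|u_+|$ on $\T$.

The holomorphic function $F:=\ell_-(u_+)\,\ell_-(u_-)$ thus satisfies
$\wind F=k$ and $|F|\geq|u_+||u_-|\geq1$ on $\T$. By \eqref{apriori},
$|F|\leq2C_r/L(E)$ for $|\Im z|\leq r$. Now \eqref{jensen} with
$y=-r\operatorname{sgn}k$ gives $e^{2\pi r|k|}\leq2C_r/L(E)$. Finally,
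$|G_k(\lambda)|=2d(E)\leq CL(E)$ by \eqref{distance}.
\end{proof}

\subsection{Lower bound}
We show that the level set of $\Im w$ corresponding to the label $k$ stays away
from the spectrum.

\begin{prop}\label{lower}
For every $\delta>0$ there is $c_\delta>0$ such that, if $k\in\Z$, $|E|\leq5$,
$\Im E>0$ and $\Im w(E)+\pi k\alpha\in\pi\Z$, then
$d(E)\geq c_\delta e^{-(1+\delta)\gamma|k|}$.
\end{prop}

\begin{proof}
Suppose that $d(E)e^{(1+\delta)\gamma|k|}\to0$ along a sequence of such pairs
$(k,E)$. All asymptotic notation refers to this sequence. Put $t:=L(E)$ and
$T:=-\ln t$. Since $d(E)\geq ct^3$, we have $T\to\infty$ and $|k|=O(T)$. Call a
quantity \textit{negligible} if it is $O(e^{-cT})$ for some $c>0$.

Let $\varepsilon:=\delta\gamma/4$. We shall prove that, far enough along the
sequence,
\begin{equation}\label{goal}
d(E)\geq e^{-(1+o(1))T}\qquad\text{and}\qquad T\leq(\gamma+2\varepsilon)|k| .
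\end{equation}
Together these inequalities contradict the choice of the sequence.

\smallskip
\textit{Step 1: two orthogonal approximate eigenvectors.} By hypothesis
$e^w=\sigma e^{t-\pi ik\alpha}$ with $\sigma=\pm1$. Let
$$
U_\pm(x):=e^{\mp\pi ikx}u_\pm(x)/\|f_\pm\|_2,
$$
and let $g_\pm$ be the first component of $U_\pm$. These are unit vectors in
the space $\CH$ of locally square integrable functions with
$g(x+1)=(-1)^kg(x)$. This space has the orthonormal basis $e^{2\pi inx}$,
$n\in\Z+\frac k2$. By \eqref{scalar},
$U_\pm=(g_\pm,\sigma e^{\mp t}g_\pm(\cdot-\alpha))$ and
$$
J_{\pm t}\,g_\pm=Eg_\pm,\qquad\text{where}\quad
J_tg:=\sigma e^tg(\cdot+\alpha)+\sigma e^{-t}g(\cdot-\alpha)+vg .
$$
Since $J_t^*=J_{-t}$, we have $E\la g_+,g_-\ra=\bar E\la g_+,g_-\ra$. As $E$ is
not real, $g_+\perp g_-$.

By \eqref{distance} there is $E_0\in\Sigma$ with $|E-E_0|\leq Ct$. Put
$J:=J_0-E_0$, so that $\|Jg_\pm\|_2=O(t)$. From $\|u_\pm\|_2\geq1$ we get
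$\|f_\pm\|_2\geq c$. Hence \eqref{apriori} with $r=h/2$ gives
$$
|\hat g_\pm(n)|\leq Ce^{T-\pi h(|n|-|k|/2)} .
$$
Let $M:=C_1T$ with $C_1$ a large constant. Let $\CP\subset\CH$ be the span of
the modes $|n|\leq M$, and let $p_\pm$ be the projection of $g_\pm$ onto $\CP$.
Then $\|g_\pm-p_\pm\|_\infty\leq t$. So $p_+,p_-$ are orthonormal up to $O(t)$,
and
$$
\|Jp_\pm\|_2=O(t),\qquad\|g_\pm\|_\infty=O(\sqrt T).
$$
For $p\in\CP$ write $\vec p(x):=(p(x),\sigma p(x-\alpha))$. Then
$\|U_\pm-\vec p_\pm\|_\infty$ is negligible.

\smallskip
\textit{Step 2: approximate eigenvectors are nowhere small.} We claim that
there is $\Lambda=e^{o(T)}$ such that
\begin{equation}\label{propagate}
\|p\|_\infty\leq\Lambda\big(|\vec p(x)|+\|Jp\|_2\big),
\qquad\forall\ p\in\CP,\ x\in\R .
\end{equation}
Let $q$ be the first $q_n$ with $q_n\geq4\pi M$. Since $\ln q_n=o(q_{n-1})$, we
have $q=e^{o(T)}$. Bernstein's inequality
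$\|p'\|_\infty\leq2\pi M\|p\|_\infty$ and \eqref{dense} give an index
$0\leq j<q$ with $|p(x+j\alpha)|\geq\frac12\|p\|_\infty$. The sequence
$n\mapsto\sigma^np(x+n\alpha)$ has initial data $\vec p(x)$. It solves
$H_{\lambda,\alpha,x}\psi=E_0\psi$ up to an error bounded at each site by
$\|Jp\|_\infty\leq\sqrt{2M+3}\,\|Jp\|_2$. Variation of constants and Corollary
\ref{growth} now give \eqref{propagate} with $\Lambda=Cq^7\sqrt M$.

Applying \eqref{propagate} to linear combinations, we obtain the following.
\begin{itemize}
\item[$(*)$] If $p_1,p_2\in\CP$ are orthonormal up to $o(1)$, and $\|Jp_1\|_2$
and $\|Jp_2\|_2$ are negligible, then for every $x$ both singular values of the
matrix $(\vec p_1(x),\vec p_2(x))$ are at least $1/(2\Lambda)$.
\end{itemize}
This applies to $p_+,p_-$. So both singular values of $(U_+(x),U_-(x))$ are at
least $1/(3\Lambda)$. The determinant of this matrix is
$(\|f_+\|_2\|f_-\|_2)^{-1}$, and therefore
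$$
\|f_+\|_\infty\|f_-\|_\infty\leq9\Lambda^2\|g_+\|_\infty\|g_-\|_\infty\leq e^{o(T)} .
$$
By \eqref{distance}, this proves the first inequality in \eqref{goal}.

\smallskip
\textit{Step 3: removing the low modes.} On Fourier coefficients,
$$
\widehat{Jp}(n)=\lambda\hat p(n+1)+\lambda\hat p(n-1)
+(2\sigma\cos2\pi n\alpha-E_0)\hat p(n).
$$
Thus $J+E_0$ is a dual operator with a real phase. Let $n_0\in\{0,\frac12\}$
belong to $\Z+\frac k2$. Summation by parts and the Cauchy--Schwarz inequality
give
$$
\lambda\det\begin{pmatrix}\hat p_+(n_0)&\hat p_-(n_0)\\
\hat p_+(n_0+1)&\hat p_-(n_0+1)\end{pmatrix}
=\sum_{n>n_0}\big(\hat p_-\widehat{Jp_+}-\hat p_+\widehat{Jp_-}\big)(n)=O(t).
$$
The smaller singular value of this matrix is therefore $O(\sqrt t)$. So some
linear combination $p$ of $p_+$ and $p_-$ satisfies
$$
\|p\|_2=1,\qquad\|Jp\|_2=O(t),\qquad
|\hat p(n_0)|+|\hat p(n_0+1)|=O(\sqrt t).
$$
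Variation of constants and the dual bound in Corollary \ref{growth} give
$|\hat p(n)|\leq C\sqrt t\,e^{(\gamma+\varepsilon)|n|}$ for all $n$. Put
$$
m:=\frac T{2(\gamma+2\varepsilon)} .
$$
Then $\hat p(n)=O(e^{-\varepsilon m})$ for $|n|\leq m+1$, which is negligible.
Consider the projections of $p$ onto the modes $n>m$ and onto the modes $n<-m$.
Since $J$ is tridiagonal, it maps both to functions of negligible norm. At
least one of the two projections has norm at least $\frac12$. Complex
conjugation commutes with $J$ and reverses the modes. After normalizing, and
conjugating if necessary, we obtain $\rho\in\CP$ such that
$$
\|\rho\|_2=1,\qquad\|J\rho\|_2\text{ is negligible},\qquad
\hat\rho(n)=0\ \text{ for }n\leq m .
$$

\smallskip
\textit{Step 4: comparing winding numbers.} The functions $\rho$ and $\bar\rho$
have no mode in common, so $(*)$ applies to them. The determinant of the
corresponding matrix is $2iQ(\vec\rho\,)$. Hence $Q(\vec\rho\,)$ never
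vanishes, and in particular $\rho$ has no real zero. Now $\rho$ is
$e^{2\pi inx}$ times a polynomial in $e^{2\pi ix}$, for some $n>m$. By the
argument principle,
\begin{equation}\label{windrho}
\wind\rho>m .
\end{equation}

Choose $a,b\in\C$ so that $s:=a\rho+b\bar\rho$ satisfies $\vec s(0)=U_+(0)$.
By $(*)$ we have $|a|+|b|\leq e^{o(T)}$, so $\|Js\|_2$ is negligible. Applying
\eqref{propagate} to $s-p_+$ at $x=0$ shows that $\|\vec s-U_+\|_\infty$ is
negligible. On the other hand, $|\ell_+(U_+)|\geq|U_+|\geq1/(3\Lambda)$ by
Lemma \ref{weyl}(1) and Step~2. Therefore
$$
\wind\ell_+(\vec s\,)=\wind\ell_+(U_+)=-k/2 .
$$

We compute the same number from $\rho$. Expanding gives
$Q(\vec s\,)=(|a|^2-|b|^2)\,Q(\vec\rho\,)$, and $Q(\vec s(0))=Q(U_+(0))>0$ by
Lemma \ref{weyl}(1). So $|a|\neq|b|$, and $Q(\vec s\,)>0$ everywhere. The first
fact gives $\wind s=\pm\wind\rho$. The second shows that $\ell_+(\vec s\,)/s$
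has positive real part, namely $1+Q(\vec s\,)/|s|^2$, so that
$\wind\ell_+(\vec s\,)=\wind s$. By \eqref{windrho} we conclude that
$|k|/2>m$. This is the second inequality in \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $0<\lambda<1$. The upper bound is Proposition \ref{upper} with
$r=(1-\delta)h$.

For the lower bound, let $\kappa\in(0,1)$ be the fractional part of $k\alpha$.
Since $N$ is bounded and uniformly continuous,
$\Im w(x+i\eta)\to\pi(1-N(x))$ uniformly in $x\in\R$ as $\eta\downarrow0$. Also
$N(-4)=0$ and $N(4)=1$. So for each small $\eta>0$ the intermediate value
theorem gives $x_\eta\in[-4,4]$ with $\Im w(x_\eta+i\eta)=\pi(1-\kappa)$.
Proposition \ref{lower} applies to $x_\eta+i\eta$. Any limit point $E_*$ of
$x_\eta$ as $\eta\downarrow0$ therefore satisfies
$$
N(E_*)=\kappa,\qquad d(E_*)\geq c_\delta e^{-(1+\delta)\gamma|k|} .
$$
Thus $E_*$ lies in an open gap with label $k$, of length at least
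$2c_\delta e^{-(1+\delta)\gamma|k|}$.

Finally, if $\lambda>1$, then $|G_k(\lambda)|=\lambda|G_k(1/\lambda)|$ by (F4),
and the result follows from the case just proved.
\end{proof}

\end{document}
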